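# The Grothendieck–Teichmüller group commutes with finite covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Drinfeld's profinite group $\widehat{GT}$ acts on the profinite fundamental groups of hyperbolic surfaces compatibly with every finite covering. We deduce that the Nakamura–Schneps subgroup is all of $\widehat{GT}$, that the Galois representation of every newform of weight at least 2 extends to $\widehat{GT}$, and that $\widehat{GT}$ acts on the maximal abelian extension of every imaginary quadratic field. The method is a profinite version of Hepworth's pasting of boundary-preserving homotopy equivalences.

## 1. Introduction

### The problem

Let $\hat F_2$ be the free profinite group on $x,y$, and put $z=(xy)^{-1}$. The group $\widehat{GT}$ consists of the pairs $F=(\lambda,f)\in\hat{\mathbb Z}^\times\times[\hat F_2,\hat F_2]$ for which
$$F_{x,y}\colon\ x\mapsto x^\lambda,\qquad y\mapsto f(x,y)^{-1}y^\lambda f(x,y)$$
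is an automorphism and, with $\mu=(\lambda-1)/2$,

- (I) $f(x,y)f(y,x)=1$,
- (II) $f(z,x)z^\mu f(y,z)y^\mu f(x,y)x^\mu=1$,
- (III) $f(x_{12},x_{23})f(x_{34},x_{45})f(x_{51},x_{12})f(x_{23},x_{34})f(x_{45},x_{51})=1$.

Here $x_{ij}$ are the standard Dehn twists in the profinite mapping class group $\hat\Gamma_{0,[5]}$ of the five-pointed sphere. The group law is composition. The Galois action on the fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ embeds $G_{\mathbb Q}$ in $\widehat{GT}$ [Dr, Ih].

Further equations for $G_{\mathbb Q}$ have been derived from higher genus and from coverings [LNS1, HLS, NS, NT, Mö]. In particular, Nakamura and Schneps used two equations, (III′) and (IV), to define a group $G_{\mathbb Q}\subset\mathrm{I}\!\Gamma\subset\widehat{GT}$. It acts on all profinite mapping class groups by explicit "lego" rules. Whether the extra conditions define a proper subgroup is a question going back to [LNS1], and it is recorded as open in 2026 in [LNS2].

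### Previous results

- Boggi [Bo] constructed outer actions of $\widehat{GT}$ on profinite and procongruence mapping class groups in all genera, compatible with embeddings of surfaces. Lochak, Nakamura and Schneps [LNS2] gave an explicit action when there is at most one marked point.
- Basualdo Bonatto and Robertson [BR] proved that the subgroup $\mathrm{I}\!\Gamma$ acts on the profinite modular operad of surfaces.
- Enriquez [En] proved that $\widehat{GT}$ satisfies Ihara's distribution relations, which come from the coverings $z\mapsto z^n$. Tsujimura [Ts] proved that an open subgroup of $\widehat{GT}$ is compatible with a given Belyi diagram. Both results concern genus zero coverings of a three-punctured sphere, mapped back to a three-punctured sphere.
- Bleher, Chinburg and Lubotzky [BCL] extended a class of nonabelian Galois representations to finite-index subgroups of $\widehat{GT}$.

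### New results

Surfaces are compact, connected and oriented. *Hyperbolic* means of negative Euler characteristic. Coverings are finite and unbranched. Coverings and homeomorphisms preserve orientation. Write $\hat\pi(S)$ for the profinite fundamental group. For a boundary circle $c$, write $x_c$ for the loop running anticlockwise around the hole.

A **$\lambda$-map** $\alpha\colon S\rightsquigarrow S'$ consists of a bijection $c\mapsto c'$ of boundary circles and an isomorphism $\hat\pi(S)\to\hat\pi(S')$, taken up to conjugation, that sends each $x_c$ to a conjugate of $x_{c'}^\lambda$. A $1$-map is **geometric** if it is a limit of maps induced by homeomorphisms. Two $\lambda$-maps $\alpha,\beta$ out of $S$ are **equivalent** if $\beta\alpha^{-1}$ is geometric.

Such maps can be pasted along boundary circles, capped with discs, and lifted to coverings (§2).

**Theorem A.** *Let $F=(\lambda,f)\in\widehat{GT}$. There is a unique way to choose, for each hyperbolic surface $S$, an equivalence class of $\lambda$-maps out of $S$, called the maps of type $F$, such that:*

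1. *on a pair of pants, $F_{x,y}$ has type $F$;*
2. *pasting and capping preserve type $F$, whenever the result is hyperbolic;*
3. *the lift of a map of type $F$ to any finite covering has type $F$.*

Parts 1 and 2 are close to the results of [Bo]. The main point is part 3. Together with capping, it covers branched coverings in every genus. Section 4 deduces equivariance for Hurwitz spaces and determines the action on mapping classes of finite order.

For the next result, let $\tau_i$ be the standard braid generators and put
$$\eta=\tau_1\tau_2\tau_1,\qquad \nu=\tau_1\tau_2,\qquad \omega=\eta^2=\nu^3.$$
Let $g\in\hat F_2$ be the unique element with $f(x,y)=g(y,x)^{-1}g(x,y)$ [LS]. In $\hat{\mathbb Z}\wr\mathbb Z/n$, let $u$ be a standard basis vector of the base and $s$ a generator of $\mathbb Z/n$. Define $-\rho_n$ to be the $u$-coordinate of $f(u,s)$. This is the usual extension to $\widehat{GT}$ of the Kummer cocycle of $n$.

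**Theorem B.** *Every element of $\widehat{GT}$ satisfies the Nakamura–Schneps relations*
$$f(\tau_1\tau_3,\tau_2^2)=g(x_{45},x_{51})f(x_{12},x_{23})f(x_{34},x_{45}),\tag{III′}$$
$$f(\tau_1,\tau_2^4)=\tau_2^{8\rho_2}f(\tau_1^2,\tau_2^2)\,\tau_1^{4\rho_2}\nu^{-6\rho_2},\tag{IV}$$
*and the harmonic and equianharmonic equations of Nakamura–Tsunogai*
$$f(\tau_1^2,\tau_2^2)=\tau_2^{-4\rho_2}f(\tau_2^2,\eta)^{-1}f(\tau_1^2,\eta)\,\tau_1^{4\rho_2},\tag{I′}$$
$$f(\tau_1^2,\tau_2^2)=\tau_2^{-3\rho_3-\mu}f(\tau_2^2,\nu)^{-1}\nu^{\mu}f(\tau_1^2,\nu)\,\tau_1^{3\rho_3-\mu}.\tag{II′}$$
*The first holds in $\hat\Gamma_{0,[5]}$ and the others in $\hat B_3$. In particular, $\mathrm{I}\!\Gamma=\widehat{GT}$.*

Thus the actions constructed in [NS] and [BR] are actions of all of $\widehat{GT}$.

**Theorem C.**

1. *For every cuspidal newform of weight $k\ge2$ and every prime $\ell$, the associated representation $G_{\mathbb Q}\to GL_2(\overline{\mathbb Q}_\ell)$ extends continuously to $\widehat{GT}$.*
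2. *For every imaginary quadratic field $K$, the restriction map $G_{\mathbb Q}\to\mathrm{Gal}(K^{ab}/\mathbb Q)$ extends to a continuous homomorphism on $\widehat{GT}$.*

We do not decide whether $G_{\mathbb Q}=\widehat{GT}$.

### Method

Hepworth [He] compares framed little discs with cacti through an operad of boundary-preserving homotopy equivalences between their realizations. These equivalences compose by pasting, because the realization of a composite is a pushout along boundary circles.

We apply the same construction to profinite equivalences of surfaces. The additional observation is that pasting commutes with lifting to coverings. This reduces every covering to the double cover of a pair of pants, which is then handled by pasting as well. Assembling actions from pairs of pants goes back to Grothendieck; see [HLS, NS].

### Standard facts

We use the following results. Further classical results are stated where they are needed. Angle brackets in a profinite group denote closed subgroups.

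**(D)** [Dr; LNS2, §2]. Put $e=\tau_2\tau_1^2\tau_2$ and $\mathbf f=f(\tau_1^2,\tau_2^2)$. Each $F\in\widehat{GT}$ defines an automorphism $\phi$ of $\hat B_4$ by
$$\tau_1\mapsto\tau_1^\lambda,\qquad\tau_2\mapsto\mathbf f^{-1}\tau_2^\lambda\mathbf f,\qquad\tau_3\mapsto f(e,\tau_3^2)^{-1}\tau_3^\lambda f(e,\tau_3^2).$$
It preserves $\hat B_3$, induces the identity on $S_4$, and satisfies $\phi(e)=e^\lambda$ and $\phi(\omega)=\omega^\lambda$.

**(C)** [Mo, Proposition 1.2]. For $m\ge1$, the centralizer of $x_c^m$ in $\hat\pi(S)$ is $\langle x_c\rangle$.

**(HR)** [HR]. In the profinite completion of a free product of finitely many cyclic groups, every nontrivial torsion element is conjugate into a finite factor. The centralizer of a nontrivial element of a finite factor is that factor.

**(HT)** (Hatcher–Thurston; see [HLS].) Any two pants decompositions of a hyperbolic surface are connected, up to isotopy, by moves that replace one curve inside a four-holed sphere or a one-holed torus.

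**(LC)** (Lüroth–Clebsch; see [Fu, §1].) A sequence of transpositions with product $1$ can be brought by Hurwitz moves to the form $(t_1,t_1,\dots,t_r,t_r)$.

## 2. Pasting and lifting

Fix $\lambda$. Let $X(S)$ be the set of equivalence classes of $\lambda$-maps out of $S$. In this section $S$ need not be hyperbolic.

### Lifting

Let $p\colon T\to S$ correspond to an open subgroup $H\subset\hat\pi(S)$, and let $\alpha\colon S\rightsquigarrow S'$ be a $\lambda$-map. Then $\alpha(H)$ defines a covering $p'\colon T'\to S'$.

The circles over $c$ correspond to the double cosets $H\backslash\hat\pi(S)/\langle x_c\rangle$. Hence $\alpha|_H$ is a $\lambda$-map $T\rightsquigarrow T'$, and corresponding circles have the same covering degree. We call it the *lift* of $\alpha$.

Lifts of geometric maps are geometric. Indeed, inner automorphisms of $\hat\pi(S')$ are limits of discrete inner automorphisms. So any representative $\gamma$ of a geometric map is a limit of isomorphisms $h_n$ of discrete groups induced by homeomorphisms. For large $n$ we have $h_n(H)=\gamma(H)$. These homeomorphisms therefore lift, and their lifts converge to $\gamma|_H$.

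We obtain a map $p^*\colon X(S)\to X(T)$, and $(pq)^*=q^*p^*$.

### Pasting

Suppose $\partial S\ne\emptyset$. Choose one base point on each boundary circle of $S$ and of $S'$. A *strict representative* of a $\lambda$-map is an isomorphism of the profinite fundamental groupoids on these points that induces the given map and sends each $x_c$ exactly to $x_{c'}^\lambda$.

**Lemma 2.1.** *Every $\lambda$-map has a strict representative. Every strict representative of a geometric map is a limit of isomorphisms induced by homeomorphisms preserving the base points.*

*Proof.* Choose one circle $c_0$, and represent $\alpha$ so that $\alpha(x_{c_0})=x_{c_0'}^\lambda$. Join its base point to each other base point by a path $p_c$. There are profinite paths $q_c$ with
$$\alpha(p_cx_cp_c^{-1})=q_cx_{c'}^\lambda q_c^{-1}.$$
Sending $p_c$ to $q_c$ gives a strict representative.

Two strict representatives differ by a natural isomorphism whose component at $c'$ commutes with $x_{c'}$. By (C), this component lies in $\langle x_{c'}\rangle$. So they differ by a limit of products of boundary Dehn twists.

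Now let homeomorphisms $h_n$ converge to a geometric map. We may assume that they preserve the base points. By compactness, a subsequence converges on the groupoid to one strict representative. The others differ from it by limits of boundary twists. ∎

Cut $S$ along a nonempty union $C$ of disjoint interior circles into pieces $S_v$, and let $\alpha_v\colon S_v\rightsquigarrow S_v'$ be $\lambda$-maps. Choose a base point on each circle of $C\cup\partial S$, and choose strict representatives of the $\alpha_v$. Glue the $S'_v$ in the same pattern, matching base points, to obtain $S'$.

Each gluing imposes a relation $x_{c_1}=x_{c_2}^{-1}$, and this is preserved by taking $\lambda$-th powers. By van Kampen's theorem, the strict representatives paste to an isomorphism of profinite groupoids. This gives a $\lambda$-map $S\rightsquigarrow S'$, which depends continuously on the representatives.

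Homeomorphisms of the pieces paste to a homeomorphism, after an isotopy fixing the base points. By Lemma 2.1, the class of the pasted map therefore depends only on the classes of the $\alpha_v$. Sliding base points along their circles does not change it. We obtain a pasting operation
$$\prod_vX(S_v)\longrightarrow X(S).$$

**Lemma 2.2.**

1. *Pasting is associative.*
2. *A disc and an annulus each carry exactly one class. Pasting on a collar does not change a class. Pasting a disc onto $c$, called capping $c$, passes to the quotient by $x_c$.*
3. *Let $p\colon T\to S$ be a covering, and let $\xi$ be pasted from classes $\xi_v$ along $C$. Then $p^*\xi$ is pasted along $p^{-1}C$ from the pullbacks of the $\xi_v$.*

*Proof.* Part 1 is associativity of colimits of groupoids.

For part 2, the boundary bijection determines a $\lambda$-map of a disc or annulus. On an annulus we may choose a strict representative fixing a transverse arc. The assertions follow from van Kampen's theorem.

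For part 3, regard $T$ as a functor $E$ from the profinite groupoid of $S$ to finite sets. The groupoid of $T$, on all points over the base points, is the action groupoid of $E$. If $\alpha$ is the pasted isomorphism, then $T'$ is given by $E\circ\alpha^{-1}$. The lift of $\alpha$ is the induced isomorphism of action groupoids, and over $S_v$ it restricts to the lift of $\alpha_v$.

The loop around a circle of degree $m$ over $c$ is a lift of $x_c^m$. It is sent to the corresponding lift of $x_{c'}^{m\lambda}$. Keeping one base point on each circle upstairs therefore gives strict representatives on the pieces, and their pasting is the lift of $\alpha$. ∎

## 3. Proof of Theorem A

Uniqueness follows from the existence of pants decompositions. We construct the required classes $\xi_S\in X(S)$ in five steps.

The first two steps use the following observation. Suppose that a group $N$ contains $\pi_1(S)$ as a normal subgroup, that conjugation by $N$ is induced by homeomorphisms of $S$, and that $\hat\pi(S)\subset\hat N$. Let $\phi\in\operatorname{Aut}(\hat N)$ restrict to a $\lambda$-map of $S$. Then

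$(\ast)$ the class of this $\lambda$-map is fixed by every $h\in N$.

Indeed, $\phi\circ\operatorname{inn}(h)=\operatorname{inn}(\phi(h))\circ\phi$, and $\operatorname{inn}(\phi(h))$ is geometric.

### Step 1. Pants

Let $P$ be a pair of pants. A *standard pair* in $\pi_1(P)$ is a generating pair $(x,y)$ such that $x,y,(xy)^{-1}$ are conjugate to the three boundary loops. Up to conjugation, any two standard pairs are related by a homeomorphism.

Take $N=B_3/\langle\omega\rangle$. Its pure subgroup is $\pi_1(P)$, with standard pair $(\tau_1^2,\tau_2^2)$, and $N$ induces all six mapping classes of $P$. The automorphism $\phi$ of (D) restricts to $F_{x,y}$. This is a $\lambda$-map, since all boundary loops are $N$-conjugate to $\tau_1^2$ and $\phi$ is trivial on $S_3$.

By $(\ast)$, its class $\xi_P$ is invariant under homeomorphisms. In particular it is independent of the standard pair.

For a pants decomposition $\mathcal D$ of a hyperbolic surface, let $\xi_{\mathcal D}$ be pasted from the classes $\xi_P$. Capping a boundary circle turns the adjacent pair of pants into an annulus. If the capped surface is hyperbolic, this annulus can be absorbed into another pair of pants. So capping $\xi_{\mathcal D}$ gives a class of the same form.

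### Step 2. Genus zero

Let $N\subset B_4$ consist of the braids whose permutation fixes $3$. The kernel of forgetting strand $3$ is $\pi_1(S)$, where $S$ is a disc with holes at $1,2,4$ and base point $3$. Conjugation by $N$ induces all mapping classes preserving the outer circle. These act transitively on the essential curves of the four-holed sphere $S$.

Let $c$ be the curve through the base point surrounding holes $1$ and $2$. It represents $e$. It cuts $S$ into two pairs of pants, with standard pairs $(e^{-1},\tau_2^2)$ and $(e,\tau_3^2)$.

We have $\tau_1^2=e^{-1}\omega$, with $\omega$ central in $B_3$. Since $f$ lies in the commutator subgroup, $\mathbf f=f(e^{-1},\tau_2^2)$. By (D), $\phi$ therefore acts as $F_{x,y}$ on each of the two standard pairs. Its restriction to $\hat\pi(S)$ represents $\xi_{\{c\}}$.

By $(\ast)$, this class is independent of $c$. By (HT), $\xi_{\mathcal D}$ is independent of $\mathcal D$ on every hyperbolic surface $S$ of genus zero. Call it $\xi_S$. Within genus zero, these classes are compatible with homeomorphisms, pasting and capping.

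### Step 3. The double cover of a pair of pants

Label the circles of $P$ by $0,1,\infty$. Let $q\colon T\to P$ be the double cover with nontrivial monodromy around $0$ and $\infty$. Then $T$ is a four-holed sphere with circles $0,\infty,1_+,1_-$. Put $\delta=q^*\xi_P$. We claim that
$$\delta=\xi_T.\tag{1}$$

Let $(\bar T,\varepsilon)$ be obtained from $(T,\delta)$ by capping $1_-$. Thus $\bar T$ is a pair of pants. Capping $1_+$ instead gives an isomorphic pair, since the deck involution fixes $\delta$.

Take a four-holed sphere $S$ with circles $0,\infty,a,b$. Let $\tilde S$ be its double cover with nontrivial monodromy exactly around $0$ and $\infty$. The circles of $\tilde S$ are $0,\infty,a_\pm,b_\pm$. Pull back $\xi_S$, and then cap $a_-$ and $b_-$. This gives a four-holed sphere $R$ with a class $\zeta$.

By Step 2 and Lemma 2.2, we can compute $\zeta$ by cutting $S$ along any essential curve. We use three curves.

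**(i)** Cut along a curve separating $\{0,a\}$ from $\{\infty,b\}$. Each half lifts to a copy of $(T,\delta)$. So $(R,\zeta)$ is pasted from two copies of $(\bar T,\varepsilon)$.

If a curve separates $\{0,\infty\}$ from $\{a,b\}$, then the first half lifts to $(T,\delta)$ and the second lifts to two copies of $(P,\xi_P)$. These copies pair the circles $a_\pm$ with the circles $b_\pm$. Both pairings occur: the curve is determined by an arc from $a$ to $b$, and passing that arc across the hole $0$ changes the pairing.

**(ii)** Choose the curve so that $a_-$ is paired with $b_-$. The copy of $P$ containing them becomes a disc. So $(R,\zeta)$ is pasted from $(\bar T,\varepsilon)$, containing $0$ and $\infty$, and from $(P,\xi_P)$.

**(iii)** Choose the curve so that $a_-$ is paired with $b_+$. Both copies of $P$ become collars. So $(R,\zeta)\cong(T,\delta)$.

Now cap the circle $0$ of $R$. By (i), the result is isomorphic to $(\bar T,\varepsilon)$. By (ii), it is isomorphic to $(P,\xi_P)$. Hence $\varepsilon=\xi_{\bar T}$.

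Description (ii) now gives $\zeta=\xi_R$, and description (iii) gives (1).

### Step 4. All genera

Let $S$ be a four-holed sphere. Its double cover with nontrivial monodromy around all four circles is a four-holed torus. Pull back $\xi_S$ and cap three circles. We obtain a class $\zeta$ on a one-holed torus $W$.

Cut $S$ along an essential curve $c$. By (1), each half lifts to $(T,\xi_T)$. After capping, one of these becomes an annulus and the other becomes $(P,\xi_P)$. Thus $\zeta=\xi_{\{\tilde c\}}$, where $\tilde c$ is either lift of $c$.

Every essential curve of $W$ is isotopic to such a lift, since essential curves in both $S$ and $W$ are classified by their slopes. So all pants decompositions of $W$ give the same class.

By Step 2 and (HT), $\xi_S:=\xi_{\mathcal D}$ is now well defined for every hyperbolic surface $S$. These classes are invariant under homeomorphisms and satisfy parts 1 and 2 of the theorem.

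### Step 5. All coverings

By Lemma 2.2(3) and Step 4, it suffices to prove $p^*\xi_P=\xi_T$ for an arbitrary covering $p\colon T\to P$ of a pair of pants.

Fill the holes of $P$ with discs $D_0,D_1,D_\infty$, and fill all holes of $T$ with discs. A degree $m$ covering of circles extends to a map of discs with $m-1$ simple branch points, at arbitrary distinct positions. So $p$ extends to a branched covering of the sphere in which every local monodromy is a transposition.

Remove small discs around all branch values, and around one further point in each of $D_0,D_1,D_\infty$. Remove their preimages as well. We obtain a covering $p^+\colon T^+\to S^+$ extending $p$.

By (LC), the branch values can be grouped in pairs, inside disjoint discs whose boundaries have trivial monodromy. We may take these discs to avoid the three further holes. Each disc meets $S^+$ in a pair of pants whose monodromy group is generated by one transposition. The rest of $S^+$ is a hyperbolic surface of genus zero with trivial monodromy.

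Thus $S^+$ has a pants decomposition such that every component lying over a pair of pants has degree $1$ or $2$. By (1), Lemma 2.2(3) and Step 4,
$$(p^+)^*\xi_{S^+}=\xi_{T^+}.\tag{2}$$

On the other hand, $\xi_{S^+}$ is pasted from $\xi_P$ and classes on the three complementary pieces. So the left side of (2) is pasted from $p^*\xi_P$ and classes on holed discs, one attached to each boundary circle of $T$. Each of these discs has at least one hole.

Cap all but one hole in each of them. They become collars. The left side of (2) becomes $p^*\xi_P$, and by Step 4 the right side becomes $\xi_T$. This proves Theorem A. ∎

## 4. First consequences

Let $\check\Gamma(S)$ be the group of geometric self-maps of a hyperbolic surface $S$. This is the congruence completion of the mapping class group $\Gamma(S)$, with boundary circles treated as punctures. It is known to equal the profinite completion in genus at most $2$; see [As, Bo]. In higher genus, Corollaries 4.3 and 4.4 concern only the congruence completion.

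**Proposition 4.1.** *For fixed $S,S'$, the pairs $(\alpha,F)$ with $\alpha\colon S\rightsquigarrow S'$ of type $F$ form a compact space. Types multiply under composition, and the maps of type $1$ are the geometric maps. Consequently, the pairs with $S'=S$ form a profinite group $\mathcal G(S)$, with an exact sequence*
$$1\to\check\Gamma(S)\to\mathcal G(S)\to\widehat{GT}\to1.$$

*Proof.* Fix a pants decomposition of $S$. A map of type $F$ has the form $\gamma\alpha_0$, where $\gamma$ is geometric and $\alpha_0\colon S\rightsquigarrow S$ is pasted from strict representatives of $F_{x,y}$. These data range over a compact space as $F$ varies. This proves compactness and surjectivity onto $\widehat{GT}$. For $F=1$ we may take $\alpha_0=\mathrm{id}$.

Let $\beta$ have type $F'$. Precomposing with a homeomorphism preserves type, so by compactness $\beta\gamma$ has type $F'$. Write $\beta\gamma=\gamma'\beta_0$ in the same way. Then $\beta\gamma\alpha_0=\gamma'\beta_0\alpha_0$, and $\beta_0\alpha_0$ is pasted from strict representatives of $(F'F)_{x,y}$. Taking $F'=F^{-1}$ also shows that inverses have type $F^{-1}$. ∎

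This defines an outer action of $\widehat{GT}$ on each $\check\Gamma(S)$. The next statement shows that it extends the Galois action.

**Proposition 4.2.** *Let $Y$ be a hyperbolic curve over $\overline{\mathbb Q}\subset\mathbb C$, and let $\sigma\in G_{\mathbb Q}\subset\widehat{GT}$. The isomorphism $\pi_1^{et}(Y)\to\pi_1^{et}(Y^\sigma)$ induced by $\sigma$ has type $\sigma$.*

*Proof.* For $\mathbb P^1\setminus\{0,1,\infty\}$, this is the definition of the embedding. By Belyi's theorem, a dense open subset of $Y$ is a finite étale cover of that curve. Lift and cap, using Theorem A. ∎

For a covering $p\colon T\to S$, let $\check\Gamma(p)\subset\check\Gamma(T)\times\check\Gamma(S)$ be the closure of the group of pairs of homeomorphisms $(\tilde h,h)$ with $p\tilde h=hp$. It is the congruence completion of the fundamental group of the corresponding component of the Hurwitz stack. Its two projections are induced by the source and target maps to moduli stacks. The origami curves of [Mö] are examples.

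**Corollary 4.3.** *Let $\alpha\colon S\rightsquigarrow S$ have type $F$, let $p'\colon T'\to S$ be the transform of $p$, and let $\tilde\alpha$ be the lift. Conjugation by $(\tilde\alpha,\alpha)$ maps $\check\Gamma(p)$ onto $\check\Gamma(p')$. After identifying $T'$ with $T$ by a homeomorphism, it represents the outer action of $F$ on both $\check\Gamma(T)$ and $\check\Gamma(S)$.*

*Proof.* By §2, $\check\Gamma(p)$ consists of the pairs $(\gamma|_H,\gamma)$, where $\gamma$ is a geometric automorphism preserving $H=\hat\pi(T)$. By Proposition 4.1, $\alpha\gamma\alpha^{-1}$ is geometric, and it preserves $\alpha(H)$. The same applies to $\alpha^{-1}$. Finally, $\tilde\alpha$ has type $F$ by Theorem A(3). ∎

**Corollary 4.4.** *If $h\in\Gamma(S)$ has finite order, then $F=(\lambda,f)$ sends the conjugacy class of $h$ in $\check\Gamma(S)$ to that of $h^\lambda$.*

Collas proved results of this kind for elements of prime order in genus $0$ and $1$. See [CM], which studies the Galois action in arbitrary genus.

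*Proof.* Realize $h$ by an action of a finite cyclic group $G$. Remove invariant discs around the points with nontrivial stabilizer. This gives a $G$-covering $T\to Q$, with monodromy $m\colon\hat\pi(Q)\to G$.

Choose $\beta\colon Q\rightsquigarrow Q$ of type $F$ preserving each boundary circle. Let $T'$ be the $G$-covering with monodromy $m'=m\beta^{-1}$. Lifting and capping give a $G$-equivariant map $S\rightsquigarrow S'$ of type $F$.

The surjections $(m')^\lambda$ and $m$ agree on all boundary loops. By Nielsen's classification of cyclic actions [Ni], two surjections onto a finite cyclic group with this property differ by a homeomorphism of $Q$ preserving each boundary circle. Its lift identifies the action of $h$ on $S'$ with the action of $h^\lambda$ on $S$. ∎

## 5. Proof of Theorem B

### Triangle subgroups

Identify $M=B_3/\langle\omega\rangle$ with $PSL_2(\mathbb Z)$ by $\tau_1(z)=z+1$ and $\tau_2(z)=z/(1-z)$.

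For $m\ge1$, the centralizer of $\tau_i^m$ in $\hat M$ is $\langle\tau_i\rangle$. Indeed, a centralizing element fixes the class of $\tau_i^{2m}$ in the abelianized pure subgroup. So it is pure after multiplication by $1$ or $\tau_i$, and (C) applies. In particular, the pure subgroup has trivial centralizer.

Put $\varrho=e^{\pi i/3}$, and consider the following pairs and hyperbolic triangles.

| $(a,b)$ | vertices |
|---|---|
| $(\tau_1,\eta)$ | $\infty,\ i,\ \varrho$ |
| $(\tau_1^2,\tau_2^2)$ | $\infty,\ 0,\ 1$ |
| $(\tau_1^2,\eta)$ | $\infty,\ i,\ 1$ |
| $(\tau_1^2,\nu)$ | $\infty,\ \varrho,\ \varrho+1$ |
| $(\tau_1,\tau_2^4)$ | $\infty,\ 0,\ 1/2$ |

In each row $a=r_1r_2$ and $b=r_2r_3$, where $r_1,r_2,r_3$ are the reflections in the right, left and bottom sides. So $a,b$ generate a triangle group $\Delta$ of finite index in $M$.

Removing neighbourhoods of the cusps and cone points from $\mathbb H/\Delta$ gives a pair of pants. All five triangles have the same orientation. Hence, for one choice of orientation of $\mathbb H$, each $(a,b)$ is the image of a standard pair.

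**Lemma 5.1.** *For each pair in the table, there is $t\in\hat{\mathbb Z}$ such that, in $\hat B_3$,*
$$\phi(b)=w^{-1}b^\lambda w,\qquad w=f(a,b)\,\tau_1^t.$$

*Proof.* The first row gives a surjection $\pi_1(P)\to M$, whose kernel is normally generated by powers of boundary loops. So $F_{x,y}$ descends to an automorphism $\psi$ of $\hat M$. Likewise, it descends to an automorphism $F_{a,b}$ of each $\hat\Delta$.

Write $\psi(\hat\Delta)=\hat\Delta'$, with $\Delta'\subset M$. The subgroups $\Delta,\Delta'$ define coverings $T,T'$ of $P$, related by a lift of $F_{x,y}$. Corresponding boundary circles lie over the same circle of $P$ with the same degree. Cap those circles which are neither cusps nor cone points of $\mathbb H/\Delta$ and $\mathbb H/\Delta'$.

By Theorem A, we obtain a map of type $F$ between pairs of pants. A pair of pants has finitely many mapping classes, so this map is $F_{x,y}$ followed by a homeomorphism. The homeomorphism matches cusps and cone orders. By rigidity of triangle groups, it induces conjugation by some $k\in PSL_2(\mathbb R)$.

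Thus, up to an inner automorphism of $\hat M$, the restriction $\psi|_{\hat\Delta}$ is $F_{a,b}$ followed by conjugation by $k$. Moreover, $kak^{-1}$ and $kbk^{-1}$ are $M$-conjugate to $a$ and $b$, because the circles and their degrees correspond.

We claim that $k\in M$. After multiplying by an element of $M$, we may assume that $k$ commutes with $a$. Then $k(z)=z+s$ for some real $s$.

- Suppose $b$ is elliptic, with fixed point $z_0=i$ or $\varrho$. Then $z_0+s$ lies in the $M$-orbit of $z_0$, which forces $s\in\mathbb Z$.
- Suppose $b=\tau_2^n$. An $M$-conjugate of $b$ fixing $s=p/q$, in lowest terms, has a matrix of trace $2$ with lower left entry $-nq^2$. Conjugation by a translation preserves that entry. So $q=\pm1$.

This proves the claim. Hence $\psi|_{\hat\Delta}=\operatorname{inn}(v)\circ F_{a,b}$ for some $v\in\hat M$.

For the second row, this says that $\psi$ and $\phi$ agree on the pure subgroup, up to an inner automorphism of $\hat M$. That subgroup is normal with trivial centralizer, so they agree on $\hat M$ up to the same inner automorphism.

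Therefore, in every row, $\phi|_{\hat\Delta}=\operatorname{inn}(v)\circ F_{a,b}$ for some $v\in\hat M$. Both $\phi$ and $F_{a,b}$ send $a$ to $a^\lambda$, so $v=\tau_1^{-t}$ for some $t$. This gives the formula modulo $\langle\omega\rangle$. The degree map $\hat B_3\to\hat{\mathbb Z}$ is injective on $\langle\omega\rangle$, and both sides have the same degree. ∎

### Two preliminary formulas

Conjugation by $\eta$ exchanges $\tau_1$ and $\tau_2$. So (I) gives $\eta\mathbf f=\mathbf f^{-1}\eta$. Conjugation by this element exchanges $\phi(\tau_1)$ and $\phi(\tau_2)$, so it differs from $\phi(\eta)$ by an element of the centre $\langle\omega\rangle$. Comparing degrees gives
$$\phi(\eta)=\eta^\lambda\mathbf f=\mathbf f^{-1}\eta^\lambda.\tag{3}$$

Next, suppose that $u$ lies in a closed abelian normal subgroup of a profinite group, written additively, and that $s^n$ centralizes this subgroup. The definition of $\rho_n$ gives
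$$f(u,s)=\sum_{j=0}^{n-1}k_j\,(s^jus^{-j}),\qquad k_0=-\rho_n,\qquad\sum_jk_j=0.\tag{4}$$
We apply this to the abelianized profinite pure braid group on three strands. It has basis $x_{12}=\tau_1^2$, $x_{23}=\tau_2^2$, $x_{13}$. In it, $\omega=x_{12}+x_{23}+x_{13}$ and $\mathbf f=0$.

### Proof of (I′)

Apply Lemma 5.1 to $(\tau_1^2,\eta)$. By (3), $\mathbf f=\bar w^{-1}w$, where $\bar w=\eta w\eta^{-1}$. Projecting to $S_3$ shows that $t$ is even.

By (4), the abelianization of $w$ is $\rho_2(x_{23}-x_{12})+(t/2)x_{12}$. It must equal that of $\bar w$, so $t=4\rho_2$. This proves (I′).

Note also that $w\in\langle\tau_1^2,\tau_2^2\rangle$. Hence $w=g(\tau_1^2,\tau_2^2)$, and $g\equiv(xy)^{\rho_2}$ modulo commutators. This is the other customary description of $\rho_2$.

### Proof of (IV)

Apply Lemma 5.1 to $(\tau_1,\tau_2^4)$. Comparing with (D), we see that $w\mathbf f^{-1}$ centralizes $\tau_2^4$. Hence
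$$f(\tau_1,\tau_2^4)=\tau_2^p\,\mathbf f\,\tau_1^q\,\omega^r$$
for some $p,q,r\in\hat{\mathbb Z}$. Projecting to $S_3$ shows that $p$ and $q$ are even.

By (I) and (4), the left side abelianizes to $2\rho_2(x_{23}-x_{13})$. Comparing coefficients gives $r=-2\rho_2$, $q=4\rho_2$ and $p=8\rho_2$.

### Proof of (II′)

Apply Lemma 5.1 to $(\tau_1^2,\nu)$. Since $\nu=\eta\tau_1^{-1}$, formula (3) gives
$$\mathbf f=\eta^\lambda\tau_1^{-\lambda}w^{-1}\nu^{-\lambda}w.$$
Using $\eta^\lambda=\omega^\mu\nu\tau_1$ and $\nu\tau_1\nu^{-1}=\tau_2$, we obtain
$$\mathbf f=\tau_2^{-2\mu-t}f(\tau_2^2,\nu)^{-1}\nu^\mu f(\tau_1^2,\nu)\,\tau_1^t.$$
It remains to show that $t=3\rho_3-\mu$.

Take the free $\hat{\mathbb Z}[1/3]$-module on $e_{12},e_{23},e_{13}$, modulo their sum. Let $\tau_i$ act on it by $v\mapsto s_iv+e_{i,i+1}$, where $s_i=(i\ \ i{+}1)$ permutes the indices. This defines an affine action of $\hat B_3$, through $\hat{\mathbb Z}^3\rtimes S_3$. The element $x_{ij}$ translates by $2e_{ij}$, and $\mathbf f$ acts trivially.

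The elements $\nu$ and $\nu^\lambda$ have the unique fixed point $v_0=(e_{12}-e_{23})/3$. Since $\phi(\tau_i)$ acts by $v\mapsto s_iv+\lambda e_{i,i+1}$, the fixed point of $\phi(\nu)$ is $\lambda v_0$. Hence $w(\lambda v_0)=v_0$.

The linear form $2v_{12}-v_{23}-v_{13}$ takes the value $1$ at $v_0$. Applying $\tau_1$ adds $2$ to its value. By (4), applying $f(\tau_1^2,\nu)$ adds $-6\rho_3$. Thus $\lambda+2t-6\rho_3=1$, as required.

### Proof of (III′)

This relation does not need Theorem A. Call its left and right sides $A$ and $B$. Both are pure mapping classes.

The element $\theta=\tau_1\tau_2\tau_1\tau_3\tau_2\tau_1\in\Gamma_{0,[5]}$ is a rotation of order $2$ fixing the fifth point. Conjugation by $\theta$ fixes $\tau_2$ and exchanges
$$\tau_1\leftrightarrow\tau_3,\qquad x_{45}\leftrightarrow x_{51}.$$
So it fixes $A$. By (I) and (III),
$$f(x_{12},x_{23})f(x_{34},x_{45})=f(x_{45},x_{51})^{-1}f(x_{34},x_{23})f(x_{12},x_{51}).$$
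Since $g(x,y)f(x,y)^{-1}=g(y,x)$, it follows that
$$B=g(x_{51},x_{45})f(x_{34},x_{23})f(x_{12},x_{51})=\theta B\theta^{-1}.$$

Now forget the fifth point. The twists $x_{45},x_{51}$ become trivial, so $B$ becomes $f(\tau_1^2,\tau_2^2)$. In $\Gamma_{0,[4]}$ we have $\tau_1\tau_3=\tau_1^2v$, where $v$ is a hyperelliptic involution and commutes with all Dehn twists. So $A$ also becomes $f(\tau_1^2,\tau_2^2)$.

Thus $A^{-1}B$ lies in the kernel $\hat\Pi$ of forgetting the fifth point, where $\Pi=\pi_1(S^2\setminus\{1,2,3,4\},5)$. It also commutes with $\theta$.

The group $\Pi\rtimes\langle\theta\rangle$ is the orbifold group of a sphere with two punctures and two cone points of order $2$. It is therefore $\mathbb Z/2*\mathbb Z/2*\mathbb Z$, with $\theta$ generating a finite factor. By (HR), the centralizer of $\theta$ in its completion is $\langle\theta\rangle$. Hence $A=B$. This completes the proof of Theorem B. ∎

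## 6. Proof of Theorem C

We apply Theorem A to isogenies of tori.

### A group of profinite isogenies

Fix an oriented two-dimensional rational vector space $V=\mathbb Q^2$, and write $\mathbf A_f$ for the finite adeles. For a lattice $L\subset V$, let $E_L=(V\otimes\mathbb R)/L$. Let $S_L$ be $E_L$ with a hole at the origin.

Let $\mathcal G(L,L')$ be the space of pairs $(\alpha,F)$ with $\alpha\colon S_L\rightsquigarrow S_{L'}$ of type $F$. Abelianization gives an isomorphism $\alpha_*\colon\hat L\to\hat L'$, and hence an element of $GL_2(\mathbf A_f)$.

For a sublattice $J\subset L$, define $J'\subset L'$ by $\hat J'=\alpha_*\hat J$. Lift $\alpha$ along the isogenies $E_J\to E_L$ and $E_{J'}\to E_{L'}$. The deck group permutes the holes simply transitively, so there is a unique lift sending the hole at the origin to the hole at the origin. Cap all other holes.

By Theorem A, the result has type $F$. It is an element of $\mathcal G(J,J')$, which we call the *restriction* of $(\alpha,F)$. Restriction is continuous, transitive and compatible with composition. It preserves the associated element of $GL_2(\mathbf A_f)$.

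Identify elements of the sets $\mathcal G(L,L')$ when they have a common restriction. The resulting classes form a group $\mathcal A$, with homomorphisms
$$\mathcal A\to\widehat{GT},\qquad\mathcal A\to GL_2(\mathbf A_f).$$
The first is surjective. Call its kernel $\mathcal K$. Linear homeomorphisms of tori embed $GL_2(\mathbb Q)^+$ in $\mathcal K$.

**Lemma 6.1.**

1. *$\mathcal G(L,L)$ embeds in $\mathcal A$ as the stabilizer of $\hat L$.*
2. *$\mathcal K$ is the completion of $GL_2(\mathbb Q)^+$ for the topology defined by all finite-index subgroups of $SL_2(\mathbb Z)$.*
3. *$\mathbb Q^\times$ is central in $\mathcal A$.*

*Proof.* By Asada's theorem [As], $\check\Gamma(S_L)$ is the profinite completion $\widehat{SL(L)}$. For $J\subset L$, restriction maps the stabilizer of $\hat J$ in this group to $\widehat{SL(J)}$. This map is the continuous extension of the inclusion of the finite-index subgroup $SL(L)\cap SL(J)$. So it is an open embedding.

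An element of $\mathcal G(L,L)$ that is trivial in $\mathcal A$ has type $1$ and a trivial restriction. It is therefore trivial.

Every geometric map $S_J\rightsquigarrow S_{J'}$ is a linear map composed with an element of $\widehat{SL(J)}$. The open embeddings above give
$$\mathcal K=GL_2(\mathbb Q)^+\cdot\widehat{SL(L)}.$$
The two factors intersect in $SL(L)$, as one sees in $GL_2(\mathbf A_f)$. This proves part 2. It also shows that the stabilizer of $\hat L$ in $\mathcal K$ is $\widehat{SL(L)}$. Since $\mathcal G(L,L)$ surjects onto $\widehat{GT}$, part 1 follows.

A scalar $z$ is central in $\mathcal K$ by part 2. For $a\in\mathcal A$, the commutator $aza^{-1}z^{-1}$ is thus central in $\mathcal K$, and it has trivial image in $GL_2(\mathbf A_f)$. By part 1 it lies in the centre $\{\pm1\}$ of $\widehat{SL(L)}$. Hence it is $1$. ∎

Suppose that $E_L$ is given the structure of an elliptic curve over $\overline{\mathbb Q}$, and that its conjugate by $\sigma$ is identified with $E_{L'}$ as an oriented Lie group. By Proposition 4.2, $\sigma$ defines an element of $\mathcal G(L,L')$ over $\sigma\in\widehat{GT}$. Its restrictions are the maps induced by $\sigma$ on the isogenous curves $E_J$.

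### Modular forms

Take $L=\mathbb Z^2$. Let $U\subset GL_2(\hat{\mathbb Z})$ be an open subgroup with $\det U=\hat{\mathbb Z}^\times$. Let $\mathcal A_U$ be its preimage in $\mathcal A$, and put $\Gamma_U=U\cap SL_2(\mathbb Z)$. Since $\widehat{SL_2(\mathbb Z)}$ surjects onto $SL_2(\hat{\mathbb Z})$, Lemma 6.1 gives an exact sequence of profinite groups
$$1\to\hat\Gamma_U\to\mathcal A_U\to\widehat{GT}\to1.\tag{5}$$
So $\widehat{GT}$ acts continuously on the finite-dimensional space
$$H_U=H^1\big(\hat\Gamma_U,\ \mathrm{Sym}^{k-2}(\mathbb Q_\ell^2)^*\big).$$

Choose an elliptic curve over $\mathbb Q$ as base point of the stack $\mathcal M_{1,1}$. Its arithmetic fundamental group is then $\widehat{SL_2(\mathbb Z)}\rtimes G_{\mathbb Q}$. By Proposition 4.2, the monodromy of the punctured universal curve identifies this group with the preimage of $G_{\mathbb Q}$ in $\mathcal G(L,L)$.

Hence the restriction of (5) to $G_{\mathbb Q}$ is the fundamental exact sequence of the modular stack of level $U$. The action of $G_{\mathbb Q}$ on $H_U$ is therefore its usual action on étale cohomology.

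Now take $U=U_1(N)$, a prime $p\nmid N$, and $\gamma=\operatorname{diag}(1,p)\in\mathcal K$. Up to normalization, the Hecke operator $T_p$ is the composite
$$H_U\xrightarrow{\ \mathrm{res}\ }H_{U\cap\gamma^{-1}U\gamma}\xrightarrow{\ \gamma\ }H_{\gamma U\gamma^{-1}\cap U}\xrightarrow{\ \mathrm{cores}\ }H_U.$$
All these levels have surjective determinant. The first and last maps are $\widehat{GT}$-equivariant, because they come from inclusions of extensions (5). The middle map is equivariant because conjugation by $\gamma$ is an isomorphism of the corresponding extensions, compatible with the coefficients, which induces the identity on $\widehat{GT}$.

So $\widehat{GT}$ preserves every simultaneous eigenspace of the $T_p$ in $H_U\otimes\overline{\mathbb Q}_\ell$. By Eichler–Shimura theory and strong multiplicity one, the eigenspace of a cuspidal newform of level $N$ and weight $k$ is two-dimensional. By Deligne [De], it realizes the associated Galois representation.

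Other normalizations differ by dualizing and by twisting with characters that factor through the cyclotomic character. Those characters extend to $\widehat{GT}$ through $\lambda$. This proves Theorem C(1).

### Complex multiplication

Let $K=\mathbb Q(u)\subset\mathbb C$, where $u^2=-D$ and $D$ is a positive integer. Identify $V$ with $K$, so that $K^\times\subset GL_2(\mathbb Q)^+$.

**Lemma 6.2.** *Every $u'\in\mathcal K$ with $(u')^2=-D$ is conjugate in $\mathcal K$ to $u$ or $-u$. If $a\in\mathcal K$ satisfies $aua^{-1}=\pm u$, then $a\in K^\times$.*

*Proof.* Use bars for images modulo $\mathbb Q^\times$, and put $\Lambda=GL_2(\mathbb Q)^+/\mathbb Q^\times$. This group is dense in $\bar{\mathcal K}$.

Every involution $j\in\bar{\mathcal K}$ lies in a compact open subgroup $W$. To construct one, intersect any compact open subgroup with its $j$-conjugate, and adjoin $j$.

By Lemma 6.1(2), $W$ is the profinite completion of $W_0=W\cap\Lambda$. The group $W_0$ is commensurable with $PSL_2(\mathbb Z)$. It is thus a Fuchsian lattice with cusps, and hence a free product of finitely many cyclic groups.

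Apply this to $j=\bar u'$. By (HR), $j$ is conjugate into $W_0$. So $u'$ is conjugate to a rational matrix with square $-D$. Such a matrix is conjugate to $u$ under $GL_2(\mathbb Q)$, and therefore to $\pm u$ under $GL_2(\mathbb Q)^+$.

For the second assertion, choose $W$ containing $\bar u$. Write $\bar a=\gamma w$, with $\gamma\in\Lambda$ and $w\in W$. Then $w\bar uw^{-1}=\gamma^{-1}\bar u\gamma$ lies in $W_0$.

Distinct conjugacy classes of involutions of $W_0$ have distinct images in the abelianization of $W$. So $w\bar uw^{-1}$ is conjugate to $\bar u$ already in $W_0$. By (HR), the centralizer of $\bar u$ in $W$ is contained in $W_0$. Hence $w\in W_0$, and $a\in GL_2(\mathbb Q)^+$.

Finally, a rational matrix of positive determinant that normalizes $K$ belongs to $K^\times$. ∎

Let
$$\mathcal N=\{a\in\mathcal A:\ aua^{-1}=\pm u\}.$$
For every $a\in\mathcal A$, the element $aua^{-1}$ lies in $\mathcal K$ and has square $-D$, by Lemma 6.1(3). So Lemma 6.2 gives an exact sequence
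$$1\to K^\times\to\mathcal N\to\widehat{GT}\to1.$$

The image of $\mathcal N$ in $GL_2(\mathbf A_f)$ consists of maps that are $K$-linear or $K$-antilinear. Dividing by $K^\times$ gives a homomorphism
$$r\colon\widehat{GT}\longrightarrow\big(\mathbf A_{K,f}^\times/K^\times\big)\rtimes\mathrm{Gal}(K/\mathbb Q).$$

To see that $r$ is continuous, take $L=\mathcal O_K$. The group $\mathcal N\cap\mathcal G(L,L)$ is compact, since it is defined by the closed condition $\alpha|_{uL}\circ u=\pm u\circ\alpha$. Its image in $\widehat{GT}$ is closed, and has finite index because the class group of $K$ is finite. So that image is open. The map $r$ is continuous on it, because $\alpha\mapsto\alpha_*$ is continuous.

It remains to compute $r$ on $G_{\mathbb Q}$. The curve $E=\mathbb C/\mathcal O_K$ has a model over $\overline{\mathbb Q}$. For $\sigma\in G_{\mathbb Q}$, we have $E^\sigma\cong\mathbb C/L'$ for a fractional ideal $L'$. Let $a\in\mathcal A$ be the resulting element over $\sigma$.

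The conjugate of the isogeny $u$ is the isogeny $\sigma(u)$, so $aua^{-1}=\sigma(u)$. Thus $a\in\mathcal N$, and $r(\sigma)$ is represented by the map $K/\mathcal O_K\to K/L'$ that $\sigma$ induces on torsion points. In particular, the component of $r(\sigma)$ in $\mathrm{Gal}(K/\mathbb Q)$ is $\sigma|_K$.

Suppose that $\sigma$ fixes $K$. By the main theorem of complex multiplication [Sh, Theorem 5.4], this map is, up to $K^\times$, multiplication by $s^{-1}$, where $s$ is an idele with Artin symbol $\sigma|_{K^{ab}}$. The Artin map identifies $\mathbf A_{K,f}^\times/K^\times$ with $\mathrm{Gal}(K^{ab}/K)$.

Therefore $r|_{G_{\mathbb Q}}$ induces an isomorphism from $\mathrm{Gal}(K^{ab}/\mathbb Q)$ onto the target of $r$. Composing $r$ with its inverse proves Theorem C(2). ∎
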